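\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{facts}[theorem]{Standard facts}

\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
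\newcommand{\Db}{\sD^b(\bP^n)}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\thick}{\mathsf{thick}}
\newcommand{\add}{\mathsf{add}}
\newcommand{\cone}{\mathsf{cone}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bi}{\bar{\imath}}
\newcommand{\bj}{\bar{\jmath}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[Stable co-t-structures for projective space]{Classification of stable
co-t-structures and exceptional collections for projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the semiorthogonal decompositions of the bounded derived category
of $\bP^n$, for every $n$ and in every characteristic: each of them comes from
a mutation of Beilinson's exceptional collection. Consequently $\Db$ contains
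no phantoms, its exceptional objects are suspensions of vector bundles, and the
Bondal--Polishchuk transitivity conjecture holds for $\bP^n$. We apply this to
list the co-t-structures in $\Db$ whose co-heart is generated by a possibly
empty exceptional collection.
\end{abstract}

\maketitle

\section*{Introduction}

J\o rgensen and Pauksztello \cite{JP} proved that every co-t-structure in the
derived category of the Kronecker algebra, or equivalently of $\bP^1$, is built
from an exceptional pair. An attempt to pass from $\bP^1$ to $\bP^n$ meets two
old problems. The first is to find the stable co-t-structures, which are the
same thing as admissible subcategories. Here one has to exclude
\emph{phantoms}, that is, non-zero admissible subcategories with trivial
Grothendieck group; their absence was conjectured by Kuznetsov and Polishchuk
\cite[Remark 1.7]{KP}. The second is to find the exceptional collections
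themselves. Bondal and Polishchuk \cite{BP} conjectured that any two full ones
are related by mutations and suspensions.

For $\bP^2$, the exceptional collections are known from \cite{GR,KuO}, and the
admissible subcategories were classified by Pirozhkov \cite{Pi}. For $\bP^3$,
transitivity was proved for full collections of vector bundles by Polishchuk
\cite{Po}, building on work of Nogin, and for full collections of complexes in
work of Nordskova and Van den Bergh \cite{NV}. To our knowledge, the existence
of phantoms has remained open for $n\geq 3$, and transitivity for $n\geq 4$.
Neither problem has a formal solution. There are rational surfaces with
phantoms \cite{Kr}. Transitivity fails for some triangulated categories
\cite{CHS}, for some smooth projective varieties \cite{No}, and even for
exceptional bases of $K_0(\bP^4)$ \cite{El}.

In this paper we solve both problems for all $n$. Let $\bK$ be an algebraically
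closed field. Call a full exceptional collection in $\Db$ \emph{standard} if it
is obtained from $(\cO,\cO(1),\ldots,\cO(n))$ by mutations and by
(de)suspending its terms.

\begin{introtheorem}\label{thm:A}
Every semiorthogonal decomposition of $\Db$ is obtained by grouping consecutive
terms of a standard collection. In particular, every admissible subcategory of
$\Db$ is generated by an exceptional collection, and there are no phantoms.
\end{introtheorem}

\begin{introtheorem}\label{thm:B}
Every exceptional collection in $\Db$ is part of a standard collection. In
particular, every exceptional object is a suspension of a vector bundle, every
exceptional collection of length $n+1$ is full, and the braid group acts
transitively on the full exceptional collections up to suspension.
\end{introtheorem}

As an application we obtain the following extension of the classification in
\cite{JP}.

\begin{introtheorem}\label{thm:C}
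The co-t-structures in $\Db$ whose co-heart is the additive closure of a
possibly empty exceptional collection are precisely the pairs
\[
\sA=\{\Sigma^pE_i\mid p\leq m_i\}^+,\qquad \sB=\{\Sigma^pE_i\mid p>m_i\}^+,
\]
where $(E_0,\ldots,E_n)$ is a standard collection of vector bundles and
$m_0\leq\cdots\leq m_n$ lie in $\bZ\cup\{\pm\infty\}$.
\end{introtheorem}

For $n=1$ the condition on the co-heart is automatic, and one recovers the four
families of \cite[Theorem 7.1]{JP}. We do not prove that it is automatic for
larger $n$.

The proof of Theorems \ref{thm:A} and \ref{thm:B} has two parts. In Sections
\ref{sec:exterior}--\ref{sec:spherical} we embed $\Db$ in the perfect derived
category of a graded exterior algebra, on which a free group of rank $n+1$ acts
by spherical twists. We show that all spherical objects come from the free
modules by these twists. This attaches an element of the free group to each
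admissible subcategory. The main new point is to measure a spherical object by
its weights for the one-parameter group
$\mathrm{diag}(t,1,\ldots,1,t^{-1})$: the two highest weight spaces of its
endomorphism complex single out a twist which simplifies it. In Section
\ref{sec:loops} we use a character with values in a non-commutative ring to
show that the resulting element is a simple loop in a disc with $n+1$ holes.
The theorems are deduced in Sections \ref{sec:sod} and \ref{sec:cot}.

Several ideas come from earlier work. The twist by an admissible subcategory is
a version of a construction in \cite{Ad,HLS}, which Pirozhkov applied to
anticanonical curves. Reducing transitivity to the Hurwitz action on tuples of
spherical twists is the strategy used for threefolds in \cite{NV}. Simplifying
spherical objects by successive twists goes back at least to \cite{IU}. Our
character was suggested by Manin's quantum symmetries \cite{Ma} and by the
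description of their representation ring in \cite{RV}. The criterion for a loop
to be simple is a form of a theorem of Turaev \cite{Tu}. We prove the versions
that we need.

\smallskip

\noindent{\bf Notation.} Throughout, $n\geq 1$ and $d=n+1$, and congruences are
modulo $d$. We write $\Sigma$ for the suspension, $\Hom^\bullet$ for a Hom
complex, and $\Hom^*(E,F)=\bigoplus_p\Hom(E,\Sigma^pF)$. Subcategories are
strictly full. As in \cite{JP}, $(-)^+$ denotes closure under extensions and
direct summands. The objects $E$ admitting a triangle
$A\to E\to B\to\Sigma A$ with $A\in\sA$ and $B\in\sB$ form $\sA*\sB$. In a
semiorthogonal decomposition $\langle\sA_1,\ldots,\sA_r\rangle$ we have
$\Hom^*(\sA_j,\sA_i)=0$ for $j>i$.

\section{Co-t-structures and exceptional collections}\label{sec:prelim}

We begin by fixing terminology and recording two classical results.

\begin{definition}
A \emph{co-t-structure} in a triangulated category $\sT$ is a pair $(\sA,\sB)$
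of additive subcategories, closed under direct summands, with
$\Sigma^{-1}\sA\subseteq\sA$, $\Sigma\sB\subseteq\sB$, $\Hom(\sA,\sB)=0$ and
$\sT=\sA*\sB$. Its \emph{co-heart} is $\sA\cap\Sigma^{-1}\sB$. It is
\emph{stable} if $\Sigma\sA=\sA$.
\end{definition}

A triangulated subcategory is \emph{admissible} if its inclusion has both
adjoints. Every component of a semiorthogonal decomposition of $\Db$ is
admissible \cite{BK}. Thus the stable co-t-structures in $\Db$ are the pairs
$(\sA,\sA^\perp)$ with $\sA$ admissible.

\begin{definition}
A sequence $(E_i)$ is an \emph{exceptional collection} if
$\Hom^*(E_i,E_i)=\bK$ and $\Hom^*(E_j,E_i)=0$ for $j>i$. It is \emph{full} if
it generates the category. A \emph{left mutation} replaces two consecutive
terms $(E,F)$ by $(F',E)$, where $F'$ is the cone of the evaluation map
$\Hom^*(E,F)\otimes E\to F$. The inverse operation is a \emph{right mutation}.
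\end{definition}

When all $\Hom^*$ are finite dimensional, a finite exceptional collection
generates an admissible subcategory, and mutations define an action of the
braid group \cite{Bo}. The next lemma is due to Gorodentsev--Rudakov \cite{GR}
and Bondal \cite{Bo}. We recall Bondal's argument to show that it works in any
characteristic.

\begin{lemma}\label{lem:bundles}
Up to suspending its terms, a standard collection consists of vector bundles
$E_i$, and for $i<j$ the space $\Hom^*(E_i,E_j)$ is non-zero and concentrated
in degree $0$.
\end{lemma}

\begin{proof}
Extend a full exceptional collection of vector bundles by
$E_{i-d}=E_i\otimes\omega$; any $d$ consecutive terms form a full exceptional
collection. Put $F_0=E_i$, and for $1\leq m\leq n$ form triangles
\[
Z_m\otimes E_{i-m}\to F_{m-1}\to F_m\to\Sigma Z_m\otimes E_{i-m},\qquad
Z_m=\Hom^*(E_{i-m},F_{m-1}).
\]
Serre duality gives $F_n\cong\Sigma^nE_i\otimes\omega$. By ascending induction,
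$Z_m$ lies in degrees $\geq 1-m$ and $F_m$ in degrees $\geq -m$. Since
$\Sigma Z_m$ is dual to $\Hom^*(F_m,E_{i-m})$, descending induction gives the
opposite bounds. The first triangle is therefore an exact sequence of sheaves
\[
0\to\Sigma^{-1}F_1\to\Hom(E_{i-1},E_i)\otimes E_{i-1}\to E_i\to 0.
\]
So left mutations preserve collections of vector bundles up to suspension, and
by duality so do right mutations. The last assertion follows for consecutive
terms, and any two terms can be made consecutive by mutations.
\end{proof}

Let $\Gamma$ be the free group on $x_0,\ldots,x_n$. A \emph{Hurwitz tuple} is
a tuple obtained from $(x_0,\ldots,x_n)$ by the moves
$(a,b)\mapsto(aba^{-1},a)$ on consecutive terms and their inverses.

\begin{theorem}[Artin; see {\cite[Theorem 1.9]{Bi}}]\label{thm:Artin}
A tuple $(t_0,\ldots,t_n)$ in $\Gamma$ is a Hurwitz tuple if and only if each
$t_i$ is conjugate to some $x_j$ and $t_0\cdots t_n=x_0\cdots x_n$.
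\end{theorem}

\section{Recapitulation on the exterior algebra}\label{sec:exterior}

Let $V$ be a vector space of dimension $d$, let $\Lambda=\Lambda V$ be its
exterior algebra, and let $\delta$ span $\Lambda^dV$. We regard $\Lambda$ as an
ordinary algebra in cohomological degree $0$, with an \emph{internal} grading
in which $V$ has degree $-1$. Let $P_j$ be the free graded right module
generated in internal degree $j$. For a complex $E$ of graded modules, write
$E_j=\Hom^\bullet(P_j,E)$ for its part of internal degree $j$, and put
$E_{\bi}=\bigoplus_{j\equiv i}E_j$.

Let $\sK$ be the thick subcategory of the derived category of graded modules
generated by the $P_j$. For an interval $I$ put
$\sK_I=\thick(P_j\mid j\in I)$. Each object of $\sK$ is represented by a
\emph{minimal} complex $X\otimes\Lambda$, where $X$ is finite dimensional and
the differential is a matrix over the radical of $\Lambda$. A homotopy
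equivalence of minimal complexes is an isomorphism.

\begin{facts}\label{facts}
\begin{enumerate}[leftmargin=*]
\item We have $\Hom^*(P_i,P_j)=\Lambda^{j-i}V$, in degree $0$. Hence
$(P_j)_{j\in\bZ}$ is exceptional and
$\sK=\langle\sK_{<a},\sK_{\geq a}\rangle$ for each $a$.
\item The \emph{window} $\sW=\sK_{[0,n]}$ is admissible in $\sK$. By \cite{Be}
there is an equivalence $\sW\simeq\Db$ taking $(P_0,\ldots,P_n)$ to the
standard collection $(\Omega^n(n),\ldots,\Omega^1(1),\cO)$. We identify the two
categories.
\item Since $\Lambda$ is Frobenius, the internal shift $\nu$ with
$\nu P_j=P_{j+d}$ is a Serre functor: $\Hom(F,\nu E)$ is dual to $\Hom(E,F)$.
\item By (1), $\Hom^*(\nu^m\sW,\nu^{m'}\sW)=0$ unless $m'-m\in\{0,1\}$.
\end{enumerate}
\end{facts}

Fix a decomposition $V=\bK e_+\oplus U\oplus\bK e_-$ and give its summands the
\emph{weights} $1,0,-1$. Weight spaces are denoted by superscripts in brackets.
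Thus the non-zero weight spaces of $\Lambda$ are
\[
\Lambda^{(\pm1)}=e_\pm\Lambda U,\qquad
\Lambda^{(0)}=\Lambda U\oplus e_+e_-\Lambda U.
\]

\begin{definition}
A \emph{weighting} of a complex of graded modules is an additional
$\mathbb{Q}$-grading, compatible with the weights of $\Lambda$ and preserved by
the differential. An object $E\in\sK$ is \emph{invariant} if $h^*E\cong E$ for
all $h\in\GL(V)$.
\end{definition}

The following facts are of a familiar kind; compare \cite{KaO} for (ii).

\begin{lemma}\label{lem:invariant}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $\Hom(E,\Sigma E)=0$, then $E$ is invariant.
\item Every admissible subcategory $\sA$ of $\sW$ is of the form $\thick(A)$
with $A$ invariant.
\item The minimal complex of an invariant object admits a weighting.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $E=(X\otimes\Lambda,D)$. The automorphism group of the graded module
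$X\otimes\Lambda$ acts on the scheme of all its differentials. The cokernel of
the tangent map to the orbit map at $D$ is $\Hom(E,\Sigma E)=0$, so the orbit
of $D$ is open. The same holds for each $h(D)$. As $\GL(V)$ is connected, all
the $h(D)$ lie in one orbit.

(ii) The projections $A$ and $A'$ of $P_0\oplus\cdots\oplus P_n$ to the
components of $\sW=\langle\sA^\perp,\sA\rangle$ generate $\sA$ and $\sA^\perp$,
respectively. We have $h^*\sA\subseteq\sA$ if and only if
$\Hom^*(h^*A,A')=0$. The set of such $h$ is open, contains $1$ and is closed
under products, so it is all of $\GL(V)$. Hence each $h^*$ commutes with the
projections, and $A$ is invariant.

(iii) Let $h_t\in\GL(V)$ act by $t^w$ in weight $w$. Consider the pairs
$(t,\phi)$, where $\phi$ is a $\bK$-linear automorphism of the minimal complex
which preserves both degrees and satisfies
$\phi(x\lambda)=\phi(x)h_t(\lambda)$. They form a linear algebraic group
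mapping onto $\mathbb{G}_m$. A maximal torus also maps onto $\mathbb{G}_m$, so
some cocharacter lifts $t\mapsto t^N$ with $N>0$. Its weights, divided by $N$,
give a weighting.
\end{proof}

\section{Basic properties of twists}\label{sec:twists}

This section attaches an endofunctor of $\sK$ to each admissible subcategory
$\sA\subseteq\sW$. Choose a weighted minimal complex $A$ generating $\sA$. For
a bounded complex $E$ of finitely generated free modules put
\[
R_mE=\Hom^\bullet(\nu^mA,E)\otimes^{\mathbf L}_{\End^\bullet(A)}\nu^mA.
\]
We compute this by the bar construction, or by the tensor product over $\bK$
when $A$ is exceptional. Then $R_m$ is a dg functor with values in K-projective
complexes, and $R_mE=0$ for almost all $m$. The object $R_mE$ lies in the
localising subcategory generated by $\nu^mA$, and the cone of the evaluation
map $R_mE\to E$ is right orthogonal to $\nu^mA$. As $\nu^m\sA$ is admissible in
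$\sK$, it follows that $R_m$ computes the right adjoint to its inclusion.

\begin{definition}
The \emph{twist} by $\sA$ is $T_\sA E=\cone(RE\to E)$, where
$R=\bigoplus_mR_m$.
\end{definition}

This is an exact endofunctor of $\sK$ commuting with $\nu$. By construction it
lifts to weighted complexes, and preserves the weights of morphisms.

\begin{proposition}\label{prop:twist}
The functor $T_\sA$ is fully faithful. Moreover,
$T_\sA\sW\subseteq\sK_{[-d,n]}$ and
\begin{equation}\label{eq:recover}
\sA=\{Y\in\sW\mid\Hom^*(Y,T_\sA\sW)=0\}.
\end{equation}
\end{proposition}

\begin{proof}
Abbreviate $\Hom^\bullet$ to $[-,-]$. The complex $[T_\sA E,T_\sA F]$ is the
total complex of
\[
[E,RF]\longrightarrow[E,F]\oplus\bigoplus_{m,m'}[R_mE,R_{m'}F]
\longrightarrow[RE,F].
\]
Let $Z$ be the subcomplex formed by $[E,F]$, the summands with $m=m'$, and
$[RE,F]$. The maps $[R_mE,R_mF]\to[R_mE,F]$ are quasi-isomorphisms, and hence
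so is the projection $Z\to[E,F]$. The map induced by $T_\sA$ is a section of
this projection. It remains to see that the quotient by $Z$ is acyclic. By
Standard facts \ref{facts}(4), this amounts to the maps
$[E,R_{m+1}F]\to[R_mE,R_{m+1}F]$ being quasi-isomorphisms. They are, because
the cone of $R_mE\to E$ is right orthogonal to $\nu^m\sA$, and so left
orthogonal to $\nu^{m+1}\sA$ by Serre duality.

For $E\in\sW$ we have $R_mE\cong0$ unless $m\in\{-1,0\}$. So there is a
triangle
\[
R_{-1}E\to\cone(R_0E\to E)\to T_\sA E\to\Sigma R_{-1}E.
\]
Its first term lies in $\nu^{-1}\sW$, which receives no maps from $\sW$. Its
second term runs through $\sA^\perp\cap\sW$. The remaining assertions follow.
\end{proof}

Put $\cH(E,F)=\bigoplus_m\Hom^\bullet(\nu^mE,F)$. This is the complex of
$\Lambda$-linear maps whose internal degree is divisible by $d$. For example,
$\cH(P_i,E)=E_{\bi}$.

\begin{definition}
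An object $S\in\sK$ is \emph{spherical} if $\dim H^*\cH(S,S)=2$. Following
\cite{ST}, we then put
\[
T_SE=\cone\Bigl(\bigoplus_m\Hom^\bullet(\nu^mS,E)\otimes\nu^mS\to E\Bigr).
\]
\end{definition}

By Serre duality the two dimensions are $\Hom(S,S)$ and $\Hom(\nu^{-1}S,S)$.
Hence $\Hom(S,\Sigma S)=0$ and $T_SS\cong\Sigma\nu^{-1}S$. An exceptional
object $S\in\sW$ is spherical, and $T_S=T_{\thick(S)}$. In particular,
\begin{equation}\label{eq:Ti}
T_iE:=T_{P_i}E=\cone(E_{\bi}\otimes\Lambda\to E)
\end{equation}
defines a fully faithful functor, which depends only on $i$ modulo $d$. Its
image contains the $P_j$ with $j\equiv i$, so \eqref{eq:Ti} shows that it is an
equivalence. We let $\Gamma$ act on isomorphism classes of objects, and on
subcategories, by $x_i\mapsto T_i$. For $g\in\Gamma$ we have
$T_{gS}(gE)\cong g(T_SE)$.

We shall need a formula for $T_i^{-1}$. Let $Z$ be a complex of graded vector
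spaces with $Z=Z_{\bi}$. Since $\Lambda$ is Frobenius, taking the coefficient
of $\delta$ is a bijection from $\Lambda$-linear maps
$E\to\nu Z\otimes\Lambda$ to $\bK$-linear maps $E_{\bi}\to Z$. Let
\[
\eta_E\colon E\to\nu E_{\bi}\otimes\Lambda
\]
be the map corresponding to the identity. It is natural in $E$ and preserves
weights.

\begin{lemma}\label{lem:inverse}
We have $T_i^{-1}E\cong\Sigma^{-1}\cone(\eta_E)$.
\end{lemma}

\begin{proof}
We may assume that $E=T_iF$ as a complex. Put $Z=F_{\bi}$. The projection
$E\to\Sigma Z\otimes\Lambda$ has co-cone $F$. Its coefficient of $\delta$ is
the projection of $E_{\bi}=Z\oplus\Sigma Z\oplus\Sigma Z\delta$ to the last
summand. This is a quasi-isomorphism, since its kernel is the cone of the
identity of $Z$. So $E\to\Sigma Z\otimes\Lambda$ is the composite of $\eta_E$
with a homotopy equivalence.
\end{proof}

\begin{lemma}\label{lem:Hurwitz}
Apply the same sequence of mutations and Hurwitz moves to $(P_0,\ldots,P_n)$
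and $(x_0,\ldots,x_n)$, obtaining $(E_0,\ldots,E_n)$ and $(t_0,\ldots,t_n)$.
Then $T_{E_i}$ acts as $t_i$ on isomorphism classes.
\end{lemma}

\begin{proof}
If $(E,F)$ is an exceptional pair in $\sW$, then $\Hom^*(\nu^mE,F)=0$ for
$m\neq0$, by Standard facts \ref{facts}(3) and (4). Its left mutation is
therefore $(T_EF,E)$. If $T_E$ and $T_F$ act as $a$ and $b$, then the left and
right mutations are $(aF,E)$ and $(F,b^{-1}E)$. Their twists act as
$(aba^{-1},a)$ and $(b,b^{-1}ab)$.
\end{proof}

\begin{lemma}\label{lem:helix}
Let $(E_0,\ldots,E_n)$ be any full exceptional collection in $\sW$. Extend it
by $E_{i+d}=\nu E_i$ and put $\sH_r=\thick(E_{r-d},\ldots,E_{r-1})$, so that
$\sH_d=\sW$ and $\sH_0=\nu^{-1}\sW$. Then $T_{E_r}\sH_{r+1}=\sH_r$ for all
$r\in\bZ$.
\end{lemma}

\begin{proof}
The extended sequence is exceptional, so by Serre duality $\Hom^*(E_i,E_j)=0$
unless $i\leq j\leq i+d$. For $r-d<j<r$, the object $T_{E_r}E_j$ is thus the
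cone of $\Hom^*(E_{r-d},E_j)\otimes E_{r-d}\to E_j$. Together with
$T_{E_r}E_r\cong\Sigma E_{r-d}$, these objects generate $\sH_r$.
\end{proof}

\section{Classification of spherical objects}\label{sec:spherical}

Call the objects $\Sigma^pP_j$ \emph{elementary}. Our aim here is to transform
any spherical object into an elementary one by twists.

\begin{notation}\label{not:S}
Let $S=(X\otimes\Lambda,D)$ be a spherical minimal complex. By Lemma
\ref{lem:invariant} it is invariant and has a weighting; we choose $X$
homogeneous. The weighting is unique up to isomorphism and adding a constant.
Indeed, given two weightings, the one-dimensional space $\Hom(S,S)$ is spanned
by a chain map which is homogeneous from one to the other, and this map is an
isomorphism. Since $S$ is indecomposable, its weights lie in one coset of
$\bZ$.

Let $s\in\GL(V)$ fix $U$ pointwise and send $e_+\mapsto e_-$ and
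$e_-\mapsto-e_+$. It negates weights and fixes $\delta$. Negating the weights
of $s^*S\cong S$ gives a second weighting of $S$. So, after adding a suitable
constant to the weights, there is a $\bK$-linear automorphism $\sigma$ of the
complex $S$ which preserves both degrees, negates weights, and satisfies
$\sigma(x\lambda)=\sigma(x)s(\lambda)$.

The extreme weights of $X$ are now $\pm k$, with $2k$ a non-negative integer.
Put $W=X^{(k)}$, $W'=X^{(-k)}$ and $w=\dim W$. The \emph{complexity} of $S$ is
the pair $(k,w)$, ordered lexicographically. Finally put $C=\cH(S,S)$.
Conjugation by $\sigma$ preserves each of the two one-dimensional pieces of
$H^*C$, so they have weight $0$. Thus
\begin{equation}\label{eq:acyclic}
C^{(l)}\text{ is acyclic for }l\neq0.
\end{equation}
\end{notation}

We shall apply \eqref{eq:acyclic} first with $l=2k+1$ and then with $l=2k$.
Setting $e_+=e_-=0$ turns $S$ into the direct sum of its weight spaces
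$X^{(l)}\otimes\Lambda U$. Let $D_+$ and $D_-$ be the resulting differentials
on $W\otimes\Lambda U$ and $W'\otimes\Lambda U$.

\begin{lemma}\label{lem:top}
We have $D_+=D_-=0$, and $W\subseteq X_{\bi}$ for some $i$.
\end{lemma}

\begin{proof}
The map $\sigma$ induces an invertible matrix $\phi$ over $\Lambda U$ with
$D_+\phi=\phi D_-$. An element $f$ of $C^{(2k+1)}$ has only one non-zero block,
a map $W'\to W\otimes e_+\Lambda U$. Since $e_+^2=0$, its differential is
$D_+f-(-1)^{|f|}fD_-$.

Suppose $D_+\neq0$, and let $c\geq1$ be the least exterior degree of its
non-zero entries. For a linear form $\xi$ on $U$, let $\theta$ be the
derivation of $\Lambda$ with $\theta(e_\pm)=0$ and $\theta(u)=\xi(u)e_+$ for
$u\in U$. On $\Lambda U$ it is contraction with $\xi$ followed by left
multiplication by $e_+$. We can therefore choose $\xi$ so that $\theta(D_+)$
has a non-zero entry in $e_+\Lambda^{c-1}U$. Now $\theta(D_+)\phi$ is an
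element of $C^{(2k+1)}$ of cohomological degree $1$, and its differential is
$\theta(D_+^2)\phi=0$. By \eqref{eq:acyclic} it equals $D_+f-fD_-$ for some
$f\in C^{(2k+1)}$. But then all entries of
\[
\theta(D_+)=D_+f\phi^{-1}-f\phi^{-1}D_+
\]
lie in $e_+\Lambda^{\geq c}U$, a contradiction.

Hence $D_\pm=0$. So $C^{(2k+1)}$ has zero differential, and must vanish. The
spaces $W$ and $W'$ occupy the same internal degrees, and $e_+\Lambda U$ is
non-zero in each exterior degree $1,\ldots,d-1$. If two of the internal degrees
of $W$ were incongruent, there would be a non-zero map
$W'\to W\otimes e_+\Lambda U$ of internal degree divisible by $d$, that is, a
non-zero element of $C^{(2k+1)}$.
\end{proof}

We call the residue class of $i$ the \emph{leading class} of $S$.

\begin{lemma}\label{lem:zero}
If $k=0$, then $S$ is elementary.
\end{lemma}

\begin{proof}
Here $X=W=X_{\bi}$, so $D=J\delta$ for a nilpotent endomorphism $J$ of $X$, and
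$C=\End(X)\oplus\End(X)\delta$. The dimension of $H^*C$ is twice that of the
graded centraliser of $J$. This centraliser contains the identity and a
homogeneous map $f$ of rank one with $Jf=fJ=0$. Hence $\dim X=1$.
\end{proof}

Now suppose that $k>0$. Let $i$ be the leading class and put $L=S_{\bi}$. This
is a complex of modules over $\bK[\delta]=\bK\oplus\bK\delta$. As
$(W\otimes e_+\Lambda U)_{\bi}=0$, and likewise for $W'$, its weights lie
between $-k$ and $k$. Its extreme weight spaces are
\begin{align*}
L^+&=W\oplus N\oplus W\delta, & N&=(X^{(k-1)}\otimes e_+\Lambda U)_{\bi},\\
L^-&=W'\oplus N'\oplus W'\delta, & N'&=(X^{(1-k)}\otimes e_-\Lambda U)_{\bi}.
\end{align*}
On $L^+$, multiplication by $\delta$ has image $W\delta$ and kernel
$N\oplus W\delta$. These are subcomplexes.

\begin{lemma}\label{lem:second}
At least one of the complexes $N\oplus W\delta$ and $L^+/W\delta$ has total
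cohomology of dimension less than $w$.
\end{lemma}

\begin{proof}
An element of $C^{(2k)}$ has three blocks, each of internal degree divisible by
$d$:
\[
W'\to W\otimes\Lambda^{(0)},\qquad W'\to X^{(k-1)}\otimes e_+\Lambda U,\qquad
X^{(1-k)}\to W\otimes e_+\Lambda U.
\]
Restrict it to $L^-$. The first two blocks together are an arbitrary linear map
$W'\to L^+$. The pairings
$e_+\Lambda^{a}U\times e_-\Lambda^{d-2-a}U\to\bK\delta$ are perfect, so the
third block amounts to an arbitrary linear map $N'\to W\delta$. Identify $L^-$
with $L^+$ by $\sigma$. Restriction is then an isomorphism from $C^{(2k)}$ to
the complex $I$ of those $\bK[\delta]$-linear endomorphisms of $L^+$ which map
$N\oplus W\delta$ into $W\delta$. By \eqref{eq:acyclic}, $I$ is acyclic.

The filtration $W\delta\subseteq N\oplus W\delta\subseteq L^+$ has subquotients
$W\delta$, $N$ and $W$. The outer two have zero differential because $S$ is
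minimal. The connecting maps
\[
\alpha\colon W\to H^*N,\qquad\beta\colon H^*N\to W\delta
\]
satisfy $\beta\alpha=0$. Let $a$ and $b$ be their ranks and put
$c=\dim H^*N$, so that $a+b\leq c$.

The induced filtration of $I$ has three subquotients, namely $\End(W)$,
$\Hom^\bullet(W,N)\oplus\Hom^\bullet(N,W\delta)$ and $\Hom^\bullet(W,W\delta)$.
The first page of its spectral sequence is
\begin{equation}\label{eq:page}
\End(W)\longrightarrow\Hom_\bK(W,H^*N)\oplus\Hom_\bK(H^*N,W\delta)
\longrightarrow\Hom_\bK(W,W\delta).
\end{equation}
Identifying $W\delta$ with $W$, the maps are $f\mapsto(\alpha f,\pm f\beta)$
and $(u,v)\mapsto\beta u\pm v\alpha$. The kernel of the first and the cokernel
of the second both have dimension $(w-a)(w-b)$. No later differential involves
the middle term, so \eqref{eq:page} is exact there. This gives
$2wc=2\bigl(w^2-(w-a)(w-b)\bigr)$, that is,
\[
w(c-a-b)+ab=0.
\]
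Both summands are non-negative. Hence $a=c$ or $b=c$.

If $c=0$, the only remaining differential must be an isomorphism
$\End(W)\to\Hom_\bK(W,W\delta)$ of cohomological degree $1$. This is
impossible, since the two sides are copies of the same non-zero finite
dimensional graded space. So $c>0$. Finally, the cohomologies of
$N\oplus W\delta$ and $L^+/W\delta$ have dimensions $w+c-2b$ and $w+c-2a$, and
one of these numbers is $w-c$.
\end{proof}

Say that a pair $(S',S)$ of spherical objects is \emph{adjacent} if
$H^*\cH(S',S)$ is non-zero and its extreme weights differ by exactly $2$. This
does not depend on the weightings. Applying a twist $T_\sA$, or an element of
$\Gamma$, to both objects does not affect it. The pair
$(\Sigma^pP_j,\Sigma^{p'}P_{j'})$ is adjacent if and only if $j\not\equiv j'$.

\begin{proposition}\label{prop:reduce}
Let $S$ be a non-elementary spherical object with leading class $i$.
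\begin{enumerate}[label=(\roman*),leftmargin=*]
\item One of $T_iS$ and $T_i^{-1}S$ has smaller complexity than $S$.
\item If $(P_j,S)$ is adjacent, then $j\equiv i$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:zero} we have $k>0$.

(i) The generators of the minimal model of a bounded free complex $E$ form the
space $H^*(E\otimes_\Lambda\bK)$. By \eqref{eq:Ti}, for $T_iS$ this is the
cohomology of the cone of the projection $L\to X$. By Lemma \ref{lem:inverse},
for $\Sigma T_i^{-1}S$ it is the cohomology of the cone of the map $X\to\nu L$
which is multiplication by $\delta$ on $X_{\bi}$ and zero in the other internal
degrees. Both cones have weights between $-k$ and $k$. In weight $k$, the first
map is surjective with kernel $N\oplus W\delta$, and the second is injective
with cokernel $L^+/W\delta$. Now apply Lemma \ref{lem:second}.

(ii) Let $j\not\equiv i$. The part of $\cH(P_j,S)=S_{\bj}$ of weight $k+1$ is
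$(W\otimes e_+\Lambda U)_{\bj}\neq0$. Its differential is given by $D_+$, so it
is zero. Using $\sigma$, we see that both weights $\pm(k+1)$ occur in the
cohomology, and they differ by more than $2$.
\end{proof}

Induction on the complexity now gives the classification.

\begin{theorem}\label{thm:spherical}
Every spherical object of $\sK$ is isomorphic to $g(\Sigma^pP_j)$ for some
$g\in\Gamma$ and $p,j\in\bZ$.\qed
\end{theorem}

\begin{corollary}\label{cor:window}
For each admissible $\sA\subseteq\sW$ there is $g\in\Gamma$ with
$T_\sA\sW=g\sW$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:twist}, the objects $S_j=T_\sA P_j$, $0\leq j\leq n$,
are spherical and pairwise adjacent, and generate $T_\sA\sW$. We are free to
apply an element of $\Gamma$ to all of them. So assume that $S_0$ is
elementary, with leading class $i$. If $S_1$ is not elementary, Proposition
\ref{prop:reduce} shows that its leading class is $i$ and that one of
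$T_i^{\pm1}$ lowers its complexity. These functors keep $S_0$ elementary. We
may thus assume that $S_0$ and $S_1$ are both elementary. Their leading classes
differ, so every $S_j$ is elementary by Proposition \ref{prop:reduce}(ii).

Write $S_j=\Sigma^{p_j}P_{l_j}$. For $j<j'$ we have $\Hom(S_j,S_{j'})\neq0$ and
$l_j\not\equiv l_{j'}$, whence $0<l_{j'}-l_j<d$. So $l_j=l_0+j$, and the $S_j$
generate $\sK_{[l_0,l_0+n]}$. This subcategory lies in the $\Gamma$-orbit of
$\sW$, by Lemma \ref{lem:helix} applied to $(P_0,\ldots,P_n)$.
\end{proof}

\section{Windows coming from simple loops}\label{sec:loops}

The element $g$ of Corollary \ref{cor:window} satisfies
$g\sW\subseteq\sK_{[-d,n]}$. In this section we determine all elements with
this property.

\subsection{A non-commutative character}

Let $B$ be a $\bK$-algebra with elements $r_0=1,r_1,\ldots,r_d$, where $r_d$ is
invertible. Choose a basis $v_1,\ldots,v_d$ of $V$, put $v_{d+1}=0$, and define
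\[
\Phi\colon\Lambda\to\Lambda\otimes B^{\op},\qquad
\Phi(v_l)=v_{l+1}\otimes1+(-1)^{l-1}v_1\otimes r_l.
\]
Every element $v\otimes1+v_1\otimes b$ with $v\in V$ has square zero, so $\Phi$
is a homomorphism of graded algebras. For $I\neq\emptyset$, a monomial $v_I$
can occur in $\Phi(v_I)$ only if $I=\{1,\ldots,a\}$ for some $a$, and then its
coefficient is $r_a$. So the trace of $\Phi$ on $\Lambda^aV$ is $r_a$, and
$\Phi(\delta)=\delta\otimes r_d$.

Moreover, $\Phi(\Lambda)$ generates $\Lambda\otimes B^{\op}$ as a right
$B^{\op}$-module. Indeed, for $I\subseteq\{1,\ldots,d-1\}$ the elements
$\Phi(v_Iv_d)=\pm v_1v_{I+1}\otimes r_d$ give all monomials containing $v_1$,
and modulo these $\Phi(v_I)$ is $v_{I+1}$.

\begin{definition}
Let $E$ be a bounded complex of finitely generated free modules. A
\emph{$\Phi$-structure} on $E$ is a $\bK$-linear chain map
$\phi\colon E\to E\otimes B^{\op}$, preserving both degrees, with
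$\phi(x\lambda)=\phi(x)\Phi(\lambda)$. Let $\chi_j\in B$ be the alternating sum
of the traces of $\phi$ on the terms of $E_j$. We say that a finitely supported
sequence $c=(c_l)_{l\in\bZ}$ in $B$ is a \emph{character} of an object of $\sK$
if some complex representing the object has a $\Phi$-structure with
\begin{equation}\label{eq:character}
\chi_j=\sum_{a=0}^dr_ac_{j+a}\quad\text{for all }j.
\end{equation}
\end{definition}

We do not need characters to be unique. Taking $\phi=\Phi$ shows that the $j$th
unit vector is a character of $P_j$.

\begin{lemma}\label{lem:character}
Let $c$ be a character of $E$, and let $\chi_j$ be given by
\eqref{eq:character}.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $E\in\sK_{[a,b]}$, then $c$ is supported in $[a,b]$.
\item Subtracting $\chi_l$ from $c_l$, for all $l\equiv i$, gives a character
of $T_iE$.
\item Subtracting $r_d^{-1}\chi_l$ from $c_{l+d}$, for all $l\equiv i$, gives a
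character of $T_i^{-1}E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $j\notin[a-d,b]$ the complex $E_j$ is acyclic. Composing $\phi$ with
linear forms on $B$ gives chain endomorphisms of $E_j$, so $\chi_j=0$. If $l$
is maximal with $c_l\neq0$, then $\chi_l=c_l\neq0$. If $l$ is minimal, then
$\chi_{l-d}=r_dc_l\neq0$.

(ii) The rule $z\otimes\lambda\mapsto\phi(z)\Phi(\lambda)$ is a
$\Phi$-structure on $E_{\bi}\otimes\Lambda$. It gives the character with entry
$\chi_l$ in each place $l\equiv i$ and zero elsewhere. The map in \eqref{eq:Ti}
respects the $\Phi$-structures, so its cone inherits one, and the characters
subtract.

(iii) On $\nu E_{\bi}\otimes\Lambda$ use the rule
$z\otimes\lambda\mapsto\phi(z)r_d^{-1}\Phi(\lambda)$, with products taken in
$B^{\op}$. It gives the character with entry $r_d^{-1}\chi_l$ in the place
$l+d$, for $l\equiv i$. By Lemma \ref{lem:inverse} it suffices to show that
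$\kappa=\phi\eta_E-(\eta_E\otimes1)\phi$ vanishes. As
$\Phi(\delta)=\delta\otimes r_d$, the coefficient of $\delta$ in $\kappa(x)$ is
zero for every $x$. Also $\kappa(x\lambda)=\kappa(x)\Phi(\lambda)$. Since
$\Phi(\Lambda)$ generates $\Lambda\otimes B^{\op}$, the coefficient of $\delta$
in $\kappa(x)\mu$ is zero for every $\mu\in\Lambda$. Hence $\kappa(x)=0$.
\end{proof}

Now let $B$ be the group algebra of $\Gamma\rtimes\langle\tau\rangle$, where
$\tau^d=1$ and $\tau x_i\tau^{-1}=x_{i+1}$, with indices modulo $d$. Take
\[
r_a=(1-x_0)\tau^a\quad(0<a<d),\qquad r_d=-x_0.
\]
Encode a sequence $c$ as the column vector $\mathbf c$ with entries
$\sum_m\tau^ic_{i-md}\,q^m$, $0\leq i\leq n$, where $q$ is a central variable.
Then \eqref{eq:character} says that $(\chi_j)$ is encoded by $G\mathbf c$,
where $G=G_0+qG_1$ and
\[
(G_0)_{ij}=\begin{cases}1-x_i&i<j,\\1&i=j,\\0&i>j,\end{cases}\qquad
(G_1)_{ij}=\begin{cases}0&i<j,\\-x_i&i=j,\\1-x_i&i>j.\end{cases}
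\]
Writing $e_{ii}$ for a matrix unit, the operations in Lemma
\ref{lem:character}(ii) and (iii) become left multiplication by the mutually
inverse matrices
\[
\rho(x_i)=1-e_{ii}G,\qquad\rho(x_i^{-1})=1+q^{-1}x_i^{-1}e_{ii}G.
\]
They define a homomorphism $\rho\colon\Gamma\to\GL_d(\bK\Gamma[q^{\pm1}])$. For
$0\leq j\leq n$, the $j$th column of $\rho(g)$, multiplied on the right by
$\tau^j$, encodes a character of $gP_j$.

Both $G_0$ and $G_1$ are invertible. So if a non-zero matrix $M$ has extreme
$q$-degrees $a\leq b$, then $MG$ has extreme degrees $a$ and $b+1$. In
particular, we can write uniquely
\begin{equation}\label{eq:M}
\rho(g)=1-M(g)G,\qquad\text{and then}\qquad M(gh)=M(g)+M(h)-M(g)GM(h).
\end{equation}

Let $m(g)$ be the value of $M(g)$ at $q=1$. At $q=1$ we have $G=y\epsilon$,
where $y$ is the column $(1-x_i)_i$ and $\epsilon$ is the row $(1,\ldots,1)$.
Recall that the Fox derivatives $\partial_i\colon\Gamma\to\bZ\Gamma$ are
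determined by $\partial_ix_i=1$, $\partial_ix_j=0$ for $j\neq i$, and
$\partial_i(gh)=\partial_ig+g\,\partial_ih$. A bar denotes the linear extension
of $g\mapsto g^{-1}$. We claim that
\begin{equation}\label{eq:Fox}
\epsilon\,m(g)\,y=1-g,\qquad(\epsilon\,m(g))_i=\partial_ig,\qquad
(m(g^{-1})\,y)_j=(1-x_j^{-1})\,\overline{\partial_jg}.
\end{equation}
All three formulas hold for $g=x_l^{\pm1}$. By \eqref{eq:M}, the function
$1-\epsilon\,m(g)\,y$ is multiplicative, which proves the first. Then
\eqref{eq:M} gives $\epsilon\,m(gh)=\epsilon\,m(g)+g\,\epsilon\,m(h)$ and
$m(gh)\,y=m(g)\,y\,h+m(h)\,y$, which prove the other two.

\subsection{Simple loops}

For $g,h\in\Gamma$ put
\[
\lambda(g,h)=\sum_{i,j}\partial_ig\;(G_0)_{ij}\,(1-x_j^{-1})\;
\overline{\partial_jh}.
\]
This is Turaev's intersection pairing for a disc with holes, and the next lemma
is a form of his criterion \cite{Tu}. We give a proof in our conventions.

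\begin{lemma}\label{lem:simple}
If $\lambda(g,g)=1-g^{-1}$ in $\bK\Gamma$, then $g=(t_r\cdots t_n)^{\pm1}$ for
a Hurwitz tuple $(t_0,\ldots,t_n)$ and some $0\leq r\leq d$.
\end{lemma}

\begin{proof}
On the boundary of a round disc mark, in this order, two points $*,*'$ and $2d$
disjoint intervals $0^-,0^+,\ldots,n^-,n^+$. Join each $i^-$ to $i^+$ by an
untwisted band. The result $Y$ is a disc with $d$ holes. Identify $\Gamma$ with
$\pi_1(Y,*)$, where $x_i$ follows a chord to $i^-$, the $i$th band, and a chord
back from $i^+$. The outer boundary is $x_0\cdots x_n$.

Lift $*$ and $*'$ to one copy of the round disc in the universal cover. Let
$\gamma_g$ be a path from $*$ to $g*$, and $\gamma'_h$ a path from $*'$ to
$h*'$. We claim that, for a suitable orientation,
\begin{equation}\label{eq:intersection}
\lambda(g,h)=\sum_{f\in\Gamma}(\gamma_g\cdot f\gamma'_h)\,f,
\end{equation}
where the dot is the algebraic intersection number. In relative homology we
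have $\gamma_g=\sum_i(\partial_ig)\gamma_{x_i}$, and similarly for $\gamma'_h$,
so it suffices to take $g=x_i$ and $h=x_j$. A chord from $*$ to $u$ crosses a
chord from $*'$ to $u'$ exactly when $u$ precedes $u'$. According as the two
chords are (outgoing, outgoing), (incoming, outgoing), (outgoing, incoming) or
(incoming, incoming), a crossing contributes $1$, $-x_i$, $-x_j^{-1}$ or
$x_ix_j^{-1}$. For $i<j$ all four occur, and for $i>j$ none does. For $i=j$,
run the two paths parallel in the band, with the first preceding the second at
$i^-$; the total is $1-x_i^{-1}$. This proves \eqref{eq:intersection}.

For $g=1$ take $r=d$. Otherwise, give $Y$ a hyperbolic metric with strictly
convex boundary, and take $\gamma=\gamma_g$ to be geodesic. Its translates are
distinct chords of a strictly convex subset of the hyperbolic plane, so two of
them meet at most once. For $f=g^{\pm1}$, the chords $\gamma$ and $f\gamma$
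share an endpoint and meet nowhere else. For $f\notin\{1,g,g^{-1}\}$ their four
endpoints are distinct. Sliding $*'$ to $*$ shows that the coefficient of $f$
in $\lambda(g,g)$ is $\pm1$ if they meet. By hypothesis they are therefore
disjoint.

So $\gamma$ projects to a simple loop at $*$. Suppose that it encloses $d-r$
holes. By the classification of surfaces, it is, up to orientation, the image
of the simple loop $x_r\cdots x_n$ under a homeomorphism of $Y$ fixing the
outer boundary pointwise. By Theorem \ref{thm:Artin}, this homeomorphism takes
$(x_0,\ldots,x_n)$ to a Hurwitz tuple.
\end{proof}

\begin{proposition}\label{prop:loops}
Let $g\in\Gamma$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $g\sW=\sW$, then $g=1$.
\item If $g\sW\subseteq\sK_{[-d,n]}$, then $g=t_r\cdots t_n$ for a Hurwitz
tuple $(t_0,\ldots,t_n)$ and some $0\leq r\leq d$.
\end{enumerate}
\end{proposition}

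\begin{proof}
(i) By Lemma \ref{lem:character}(i), $\rho(g)$ is constant in $q$. Hence
$M(g)=0$, and $g=1$ by \eqref{eq:Fox}.

(ii) Since $g$ commutes with $\nu$, we have $g\sK_{<0}\subseteq\sK_{<0}$ and
$g\sK_{\geq2d}\subseteq\sK_{\geq d}$. So $g^{-1}\sW$ is left orthogonal to
$\sK_{<0}$ and right orthogonal to $\sK_{\geq2d}$, that is,
\begin{equation}\label{eq:ginverse}
g^{-1}\sW\subseteq\sK_{[0,n+d]}.
\end{equation}
By Lemma \ref{lem:character}(i), $\rho(g)$ involves only the powers $q^0,q^1$,
and $\rho(g^{-1})$ only $q^{-1},q^0$. Hence $M(g)=m(g)$ and
$M(g^{-1})=q^{-1}m(g^{-1})$. Expand $M(gg^{-1})=0$ by \eqref{eq:M} and take the
coefficient of $q^{-1}$. This gives
\[
m(g^{-1})=m(g)\,G_0\,m(g^{-1}).
\]
Multiplying by $\epsilon$ on the left and $y$ on the right, and using
\eqref{eq:Fox}, we obtain $1-g^{-1}=\lambda(g,g)$. Lemma \ref{lem:simple} now
gives $g=(t_r\cdots t_n)^{\pm1}$.

Suppose that $g^{-1}=t_r\cdots t_n$, and let $(E_i)$ be a standard collection
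corresponding to $(t_i)$ as in Lemma \ref{lem:Hurwitz}. By Lemma
\ref{lem:helix}, $g^{-1}\sW=\sH_r$ contains $E_{r-d}$. Then
\eqref{eq:ginverse} forces $r=d$, so that $g=1$ is the empty product.
\end{proof}

\section{Classification of semiorthogonal decompositions of $\Db$}
\label{sec:sod}

We now combine the two parts of the argument.

\begin{theorem}\label{thm:admissible}
Every admissible subcategory $\sA$ of $\Db$ equals $\thick(E_r,\ldots,E_n)$ for
a standard collection $(E_0,\ldots,E_n)$ and some $0\leq r\leq d$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:window} and Proposition \ref{prop:twist}, there is
$g\in\Gamma$ with $g\sW=T_\sA\sW\subseteq\sK_{[-d,n]}$. Proposition
\ref{prop:loops}(ii) gives $g=t_r\cdots t_n$ for a Hurwitz tuple. Let $(E_i)$
be a corresponding standard collection. By Lemmas \ref{lem:Hurwitz} and
\ref{lem:helix}, $T_\sA\sW=\thick(E_{r-d},\ldots,E_{r-1})$. There are no maps
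from $\sW$ to the $E_i$ with $i<0$. So \eqref{eq:recover} says that $\sA$ is
the left orthogonal of $E_0,\ldots,E_{r-1}$ in $\sW$, which is
$\thick(E_r,\ldots,E_n)$.
\end{proof}

\begin{theorem}\label{thm:transitive}
Every full exceptional collection in $\Db$ is standard.
\end{theorem}

\begin{proof}
The collection has $d$ terms, this being the rank of $K_0(\bP^n)$; call them
$F_0,\ldots,F_n$. By Theorem \ref{thm:admissible} applied to $\thick(F_i)$,
each $F_i$ belongs to some standard collection. By Lemma \ref{lem:Hurwitz},
$T_{F_i}$ acts as a conjugate $t_i$ of some $x_j$. Lemma \ref{lem:helix} gives
\[
t_0\cdots t_n\sW=\nu^{-1}\sW=x_0\cdots x_n\sW,
\]
so $t_0\cdots t_n=x_0\cdots x_n$ by Proposition \ref{prop:loops}(i). By Theorem
\ref{thm:Artin}, $(t_i)$ is a Hurwitz tuple. Let $(E_i)$ be a corresponding
standard collection. Then $T_{E_i}\sW=t_i\sW=T_{F_i}\sW$, and
\eqref{eq:recover} gives $\thick(E_i)=\thick(F_i)$. Thus $F_i$ is a
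(de)suspension of $E_i$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
By Theorem \ref{thm:admissible}, each component of a semiorthogonal
decomposition is generated by an exceptional collection. The concatenation of
these collections is full, hence standard by Theorem \ref{thm:transitive}. This
proves Theorem \ref{thm:A}. In the same way, any exceptional collection can be
completed by a collection generating its right orthogonal, and the result is
standard. Together with Lemma \ref{lem:bundles}, this proves Theorem
\ref{thm:B}.
\end{proof}

\section{Classification of co-t-structures with exceptional co-heart}
\label{sec:cot}

Finally we turn to co-t-structures which need not be stable. We use the
following fact \cite[Theorem 4.3.2]{Bk}. If $\Hom(M,\Sigma^pM)=0$ for all
$p>0$, then
\[
\sA_M=\{\Sigma^pM\mid p\leq0\}^+,\qquad\sB_M=\{\Sigma^pM\mid p>0\}^+
\]
is a co-t-structure in $\thick(M)$ with co-heart $\add(M)$.

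\begin{lemma}\label{lem:three}
Let $(\sA,\sB)$ be a co-t-structure in $\Db$ with co-heart $\add(M)$, where
$\thick(M)$ is admissible. Put $\sA_\infty=\bigcap_p\Sigma^p\sA$ and
$\sB_\infty=\bigcap_p\Sigma^p\sB$. Then
\[
\sA=\sA_\infty*\sA_M,\qquad\sB=\sB_M*\sB_\infty,\qquad
\Db=\langle\sB_\infty,\thick(M),\sA_\infty\rangle.
\]
\end{lemma}

\begin{proof}
For $A\in\sA$, take a triangle $A'\to A\to C\to\Sigma A'$ with $C\in\thick(M)$
and $\Hom^*(A',M)=0$. For $p>0$ we have
$\Hom(C,\Sigma^pM)\cong\Hom(A,\Sigma^pM)=0$. So $C\in\sA_M\subseteq\sA$, and
hence $A'\in\sA$. Now take a triangle $A''\to A'\to C'\to\Sigma A''$ with
$A''\in\Sigma^{-1}\sA$ and $C'\in\Sigma^{-1}\sB$. Then $C'$ lies in the
co-heart, so the map $A'\to C'$ is zero and $A'$ is a summand of $A''$. Thus
$\Sigma A'\in\sA$. Repeating this step gives $A'\in\sA_\infty$. This proves the
first equality, and the second is dual. The three thick subcategories in the
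last equality are semiorthogonal because $\Hom(\sA,\sB)=0$, and they generate
because $\Db=\sA*\sB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that the co-heart of $(\sA,\sB)$ is $\add(M)$, with $M$ the sum of an
exceptional collection. By Lemma \ref{lem:three}, Theorems \ref{thm:admissible}
and \ref{thm:transitive}, and Lemma \ref{lem:bundles}, there is a standard
collection of vector bundles $(E_i)$ divided into three consecutive blocks. The
first generates $\sB_\infty$, the last generates $\sA_\infty$, and
$M=\bigoplus\Sigma^{m_i}E_i$ is a sum over the middle one. Put $m_i=-\infty$ on
the first block and $m_i=\infty$ on the last. In the middle block we have
$m_i\leq m_{i+1}$, because $\Hom(E_i,E_{i+1})\neq0$ while
$\Hom(M,\Sigma^pM)=0$ for $p>0$. Lemma \ref{lem:three} now gives the stated
form of $(\sA,\sB)$.

Conversely, let $(\sA,\sB)$ be defined by a standard collection and a sequence
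$(m_i)$. By Lemma \ref{lem:bundles} we have $\Hom(\sA,\sB)=0$, and the sum $M$
of the $\Sigma^{m_i}E_i$ with $m_i$ finite satisfies $\Hom(M,\Sigma^pM)=0$ for
$p>0$. Let $\sA'\subseteq\sA$ and $\sB'\subseteq\sB$ be the thick subcategories
generated by the $E_i$ with $m_i=\infty$ and $m_i=-\infty$, respectively. Then
\[
\Db=\sA'*\thick(M)*\sB'=\sA'*\sA_M*\sB_M*\sB'\subseteq\sA*\sB,
\]
so $(\sA,\sB)$ is a co-t-structure. Its co-heart lies in
${\sA'}^\perp\cap{}^\perp\sB'=\thick(M)$, and therefore equals the co-heart
$\add(M)$ of $(\sA_M,\sB_M)$.
\end{proof}

\end{document}
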